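# Isolating a Perfect Matching in a General Graph with Logarithmically Many Random Bits: Generator, Dimension Bounds, and Optimality of the Seed Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weighting of the edges of a graph is *isolating* if exactly one perfect matching has minimum weight. Independent random weights are isolating with good probability, and generating such weights from few random bits is a long-standing problem in derandomization. For general graphs on $n$ vertices, Svensson and Tarnawski (2017) obtained quasi-polynomially bounded isolating weights from $O(\log^3 n)$ random bits. We construct an explicit generator that uses $O(\log n)$ random bits, never looks at the graph, and outputs quasi-polynomially bounded weights that are isolating with probability $1-1/\mathrm{poly}(n)$. This seed length is optimal up to a constant factor, and it reduces the size of the isolating family from $n^{O(\log^2 n)}$ to $n^{O(1)}$. The proof combines a structure theorem for faces of the matching polytope, a sampling lemma that needs only approximate pairwise independence, and a schedule that reads each random bit many times. The weights are not polynomially bounded, so the result does not place matching in NC.

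## 1 Introduction

### 1.1 How many random bits does it take to isolate a perfect matching?

Mulmuley et al. (1987) showed that independent uniform edge weights from a range of polynomial size are isolating with probability at least $1/2$. They used this Isolation Lemma to find perfect matchings in randomized parallel time. Their weights are *oblivious*: they are drawn for all pairs of vertices without reference to the graph. Chari et al. (1995) reduced the number of random bits to $O(\log Z+\log m)$ for a family of $Z$ subsets of $m$ elements, and showed that this is optimal for arbitrary families with polynomially bounded weights. A much shorter seed must therefore use the structure of matchings.

A generator spends two resources: the length of its seed and the length of its weights. Giving the $e$-th edge weight $2^e$ needs no seed, but these weights have order $n^2$ bits. A counting argument shows that both lengths can be $O(\log n)$, but gives no construction. We ask how short the seed of an explicit generator can be when the weights have polylogarithmically many bits, as they do in the derandomizations described next. The answer is $\Theta(\log n)$.

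### 1.2 Shrinking faces as a route to isolation

Fenner et al. (2016) isolated bipartite perfect matchings by minimizing a sequence of weightings lexicographically. Each weighting removes the short cycles from the current face of the matching polytope and costs $O(\log n)$ random bits. Gurjar and Thierauf (2017) extended the method to matroid intersection, and Gurjar et al. (2021) to polytopes with totally unimodular faces. Svensson and Tarnawski (2017) handled the odd-set constraints of general graphs with $O(\log^2 n)$ weightings. To our knowledge, theirs is the shortest published seed for general graphs with quasi-polynomially bounded weights. Table 1 compares the parameters.

**Table 1.** Explicit oblivious isolation of a perfect matching on $n$ vertices.

| Construction | Graphs | Random bits | Bits per weight |
|---|---|---|---|
| Mulmuley et al. (1987) | general | $O(n^2\log n)$ | $O(\log n)$ |
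| Fenner et al. (2016) | bipartite | $O(\log^2 n)$ | $O(\log^2 n)$ |
| Svensson and Tarnawski (2017) | general | $O(\log^3 n)$ | $O(\log^3 n)$ |
| Theorem 1 | general | $O(\log n)$ | $O(\log^{20} n)$ |

Longer weights have been traded for shorter seeds before. Van Melkebeek and Prakriya (2019) isolated paths in layered digraphs with both lengths $O(\log^{3/2}n)$, and Nederlof et al. (2022) studied the trade-off on decomposable graphs. More recently, Chatterjee et al. (2026) placed bipartite matching in NC by an algebraic method that avoids isolation.

### 1.3 Fresh randomness; long cycles; odd sets

Three obstacles stand in the way of a logarithmic seed. First, the current face depends on all earlier random choices, so each round appears to need fresh bits. Second, ties in later rounds involve long cycles, and hashing an arbitrary long cycle to a nonzero value takes order $\log n$ bits. Third, the directions of a face in a general graph do not form the cycle space of a graph, because they also obey a laminar family of odd-set equations.

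### 1.4 Reading one seed many times; caveats

Our generator breaks ties deterministically. It uses randomness only to rank the edges, so that the highest-ranked edges of the remaining ties are confined, up to a few exceptions, to a small set. A ranking that has this property for one face keeps it for every subface. The bits of the last $2^j$ rounds can therefore be read again as the seed of a strong sampler, which we analyze against the face as it stood $2^j$ rounds earlier. As a result, each round spends $O(\log\log n)$ new bits and divides our bound on the expected number of independent ties by a polylogarithmic factor. A structure theorem (Proposition 1) shows that the odd-set equations cost only logarithmic factors in this argument.

The result settles the seed length and leaves the weight length open. Our weights are longer than those of Svensson and Tarnawski (2017), so they do not improve the processor count of parallel matching algorithms. We have not optimized the constants or the exponent 20.

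## 2 Generator design

### 2.1 Seed; windows; rankings

Let $n\ge4$ be even and let $0<\delta\le1/2$ be the allowed failure probability. Input graphs have vertex set $\{1,\dots,n\}$. We add a vertex $0$ and put $V=\{0,\dots,n\}$. Let $E$ be the set of all pairs in $V$, identified with $\{1,\dots,m\}$. Logarithms are to base two. Put $\ell=\lceil\log(m+1)\rceil$, so that $\ell\ge1+\log|V|$. Let $\Lambda=2^b$ be the least power of two with $\Lambda\ge2^{13}\ell$, and define

$$
g=\Lambda^{16},\qquad R=\left\lceil\frac{\log(m/\delta)}{b}\right\rceil,\qquad K=\lceil\log R\rceil,\qquad \Lambda_j=\Lambda^{2^j}.
$$

The seed consists of independent uniform blocks $s_i$ of $66b$ bits, for $-2^{K+1}<i\le R$. Its length is at most $330Rb=O(\log(n/\delta))$.

There are $R$ rounds. Round $i\in\{1,\dots,R\}$ reads the blocks in the *windows*

$$
I_{ij}=\{i-2^{j+1}+2,\ \dots,\ i-2^j+1\},\qquad j=K,K-1,\dots,0.
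$$

For fixed $i$, these windows are disjoint and consecutive. Window $I_{ij}$ has $2^j$ blocks, and the last window is $\{i\}$.

Split the bits of $I_{ij}$ into two halves. Read each half as a triple $(x,\alpha,\beta)$ of elements of the field with $\Lambda_j^{11}$ elements. Let $P_e$ be the polynomial whose coefficients are the binary digits of $e$. The triple defines a *sample* $\xi\in\{0,1\}^E$, in which $\xi_e=1$ exactly when the first $7b2^j$ bits of $\alpha P_e(x)+\beta$ vanish.

This is a standard almost universal hash (Wegman and Carter, 1981). For $e\ne f$, we have $P_e(x)=P_f(x)$ with probability at most $\ell\Lambda_j^{-11}\le\Lambda_j^{-10}$. For every other $x$, the two hash values are independent and uniform. Hence, with $p=\Lambda_j^{-7}$ and $\varepsilon=\Lambda_j^{-3}$,

$$
\Pr(\xi_e=1)=p,\qquad \Pr(\xi_e=\xi_f=1)\le(1+\varepsilon)p^2\quad(e\ne f).\tag{1}
$$

The *rank* $r_i(e)$ is the string of the $2(K+1)$ sample bits of $e$ in round $i$, listed from the earliest half-window to the latest. Ranks are ordered lexicographically, with $1$ above $0$. The edges of a given rank form a *tier*. There are $4^{K+1}<16R^2$ tiers, some of which may be empty.

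### 2.2 From rankings to weights

Fix a prime $q$ with $m<q\le2m$. For each tier of round $i$ and each $k\in\{0,\dots,g-1\}$, form a *row* in $\mathbb Z^E$ that equals $e^k \bmod q$ on the tier and zero elsewhere. Vandermonde determinants on distinct points are nonzero modulo $q$, and hence nonzero as integers. Any $g$ or fewer columns of a tier are therefore independent over $\mathbb R$, which gives the following property.

> **(V)** If $u\in\mathbb R^E$ is orthogonal to all rows of round $i$, then on each tier of $r_i$ it either vanishes or has more than $g$ nonzero entries.

List all rows round by round as $v_1,\dots,v_J$, where $J=R\,4^{K+1}g$. The generator outputs

$$
w=\sum_{a=1}^{J}(mq)^{J-a}v_a .
$$

Each row sums to less than $mq$ on any subset of $E$. Minimizing $w$ is thus the same as minimizing $v_1,\dots,v_J$ lexicographically. Each weight has $O(J\ell)=O(R^3\ell^{17})$ bits. The fields can be constructed deterministically (Shoup, 1990), so $w$ is computable from the seed in time polynomial in $n$ and $\log(1/\delta)$.

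## 3 Notation: tie spaces and exposed edges

### 3.1 Critical faces and their tie spaces

We identify sets of edges with their indicator vectors. Write $E(S)$ for the pairs inside $S\subseteq V$, $\partial v$ for the pairs containing $v$, and $u(A)=\sum_{e\in A}u_e$. By Edmonds (1965), the convex hull of the matchings on $V$ is described by

$$
x\ge0,\qquad x(\partial v)\le1\quad(v\in V),\qquad x(E(S))\le\tfrac12(|S|-1)\quad(|S|\text{ odd}).\tag{2}
$$

Call a face of this polytope *critical* if each of its matchings misses exactly one vertex, called its *hole*, and every vertex is the hole of some matching in the face. The *tie space* of a critical face $F$ is

$$
L(F)=\operatorname{span}\{M-M' : M,M'\text{ are matchings in }F\text{ with the same hole}\}.
$$

Minimizing a linear function $a$ separately for each hole turns a critical face into a critical face. To see this, let $\pi_v$ be the minimum for hole $v$. The affine function $a\cdot x-\sum_v\pi_v(1-x(\partial v))$ is nonnegative on the matchings of $F$ and vanishes exactly on those that survive.

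Now let $G$ be a graph on $\{1,\dots,n\}$ that has a perfect matching, and let $c$ be real edge costs. Join $0$ to all other vertices at cost zero. The matchings of the enlarged graph that miss exactly one vertex form a critical face: to miss $v\neq 0$, take a perfect matching of $G$ and match the partner of $v$ to $0$ instead.

Minimize $c$ for each hole to obtain $F_0$. Then minimize the rows in order, again for each hole, and let $F_i$ be the face reached after round $i$. Put $L_i=L(F_i)$ for $i\ge0$, and $L_i=L_0$ for $i<0$. These spaces have three properties. First, they decrease with $i$. Second, $L_i$ is determined by the blocks with index at most $i$. Third, for $i\ge 1$, $L_i$ is orthogonal to the rows of round $i$.

The matchings with hole $0$ are perfect matchings of $G$. Thus, if $L_R=\{0\}$, exactly one minimum-cost perfect matching of $G$ minimizes $w$.

### 3.2 Graph-like subspaces; exposed edges

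Call a subspace $L\subseteq\mathbb R^E$ *graph-like* if it has a basis with the following property. For every nonempty $T\subseteq E$, there is a list of at most $28\ell|T|$ vectors in $\mathbb R^T$ such that, for all but at most $|T|$ basis vectors $z$, the restriction $z|_T$ is a linear combination of at most two listed vectors. The list may depend on $T$, but the basis may not.

A *ranking* $r$ is any partition of $E$ into linearly ordered tiers. Given a subspace $L$ and a set $T\subseteq E$, call an edge $e$ *exposed* if some $u\in L$ has $u_e\ne0$, vanishes on $T$, and vanishes on all tiers above that of $e$. Write $X(L,r,T)$ for the set of exposed edges. It follows from the definition that

$$
L'\subseteq L\quad\Longrightarrow\quad X(L',r,T)\subseteq X(L,r,T).\tag{3}
$$

For $\xi\in\{0,1\}^E$, let $(r,\xi)$ be the ranking that splits each tier of $r$ in two and places the edges with $\xi_e=1$ above the others.

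## 4 Isolation guarantees

### 4.1 Dimension bounds for a fixed face

We begin with two deterministic statements. All proofs are in Supplemental Material A.

**Proposition 1.** *The tie space of every critical face is graph-like.*

**Remark 1.** In the cycle space of a graph, a fundamental cycle is one edge plus the difference of two paths to a root, and these paths have at most $|T|+1$ restrictions to $T$. In Proposition 1, matchings with a prescribed hole take the place of the root paths. Nested odd sets increase the length of the list by only a logarithmic factor.

Proposition 2 converts the absence of sparse ties into a bound on the dimension.

**Proposition 2.** *Let $L$ be graph-like and let $A,T\subseteq E$. Suppose that every nonzero $u\in L$ that vanishes on $T$ has more than $g$ nonzero entries in $A$. Then*

$$
\dim L\le200\,\ell\left(|T|+\frac{9\ell^2|A|}{g}\right).
$$

**Remark 2.** The bound depends on $|A|$ rather than on the total number of edges. A fixed polylogarithmic $g$ therefore suffices in every round, provided that the set of exposed edges shrinks along with the dimension.

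### 4.2 Isolation under a reused seed

Proposition 3 shows that one sample shrinks the set of exposed edges. It holds for every real subspace.

**Proposition 3.** *Fix a subspace $L\subseteq\mathbb R^E$ of dimension $d$, a ranking $r$, and a set $T\subseteq E$. Let $\xi$ satisfy (1) for some $p,\varepsilon\in(0,1)$. Then there is a set $T'\supseteq T$, depending on $\xi$, such that*

$$
\mathbb E\,|T'\setminus T|\le8\varepsilon d,\qquad
\mathbb E\,|X(L,(r,\xi),T')|\le p\,|X(L,r,T)|+\frac{d}{p\varepsilon}.
$$

**Remark 3.** This is a limited-independence counterpart of the sampling lemma of Karger et al. (1995), with the set $T'$ absorbing the failures. The proof uses the leverage-score reweighting of Cohen et al. (2015) and a second-moment calculation of the kind used in sampled matrix multiplication (Drineas et al., 2006). Comparing a dimension with a Frobenius norm is also the idea behind the dimension expanders of Lubotzky and Zelmanov (2008).

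Combining the three propositions gives the main result.

**Theorem 1.** *The generator of Section 2 uses $O(\log(n/\delta))$ random bits and outputs nonnegative integer weights $w$ with $O(\log^{17}n\cdot\log^3(n/\delta))$ bits each. Let $G$ be any graph on $\{1,\dots,n\}$ with a perfect matching, and let $c$ be any real edge costs. With probability at least $1-\delta$, exactly one of the minimum-cost perfect matchings of $G$ minimizes $w$.*

**Remark 4.** Taking $c=0$ gives isolation in the usual sense. The samples of different rounds share bits and are strongly dependent. The proof needs only that each sample be independent of the bits that precede it; (3) takes care of everything that happens later.

The generator depends only on $m$ and $\delta$, so it can be run on any ground set. Proposition 4 records a second application.

**Proposition 4.** *Let two matroids on $\{1,\dots,m\}$, with $m\ge2$, have a common base. With probability at least $1-\delta$, exactly one common base minimizes $w$. The seed length is $O(\log(m/\delta))$.*

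## 5 Revisiting the number of random bits

### 5.1 Can the seed be shorter?

The next bound is a direct consequence of a theorem of Kane et al. (2017).

**Proposition 5.** *Suppose that an oblivious generator uses $s$ random bits, outputs weights in $\{0,\dots,W\}$ for an integer $W\ge1$, and is isolating with probability at least $1-\delta$ on every $n$-vertex graph with a perfect matching. Then $2^s\ge h/\delta$ for every positive integer $h$ such that $h\log(nW)<n/4-2$.*

When $\log W\le n^{1-\gamma}$ for a constant $\gamma\in(0,1)$, this gives $s\ge\gamma\log n+\log(1/\delta)-O(1)$ for large $n$. The seed length of Theorem 1 is therefore optimal up to a constant factor whenever $\delta\ge2^{-\mathrm{polylog}(n)}$. This remains true if the competing generator is not explicit and uses much longer weights.

### 5.2 A polynomial-size isolating family

Take $\delta=1/n$ and enumerate the seeds. This constructs, in deterministic polynomial time, a list of $n^{O(1)}$ weightings with $O(\log^{20}n)$-bit weights. For every $n$-vertex graph with a perfect matching, all but at most a $1/n$ fraction of the list is isolating.

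One consequence is that a perfect matching can be found deterministically from a single round of parallel queries for minimum weights of perfect matchings. For each weighting in the list and each edge $e$, ask for the minimum in $G$ and in $G-e$, where the answer is infinite if no perfect matching exists. For an isolating weighting, the edges whose deletion raises the minimum form a perfect matching. The reduction of Anari and Vazirani (2020) uses polylogarithmically many adaptive rounds, but needs only polynomially bounded weights.

## 6 Discussion

With quasi-polynomially bounded weights, isolating a perfect matching in a general graph takes $\Theta(\log n)$ random bits, and an explicit generator attains this bound. The argument uses the structure of matchings only through Proposition 1. It applies to any family of sets for which the direction spaces of the faces are graph-like.

The remaining problem is to shorten the weights to $O(\log n)$ bits while keeping a logarithmic seed. An NC-computable generator with those parameters would place general matching in NC. Our weights are long mainly because each round applies $g$ rows to every tier in order to obtain (V). We do not know how to replace these rows by a single weighting of polylogarithmic range drawn with $O(\log\log n)$ new bits.

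## Supplemental Material A: Proofs

### A.1 Proof of Proposition 1

Let $F$ be a critical face, let $L=L(F)$, and let $E_F$ be the union of the matchings in $F$. Call an odd set *tight* if its inequality in (2) is an equality throughout $F$. Let $\mathcal S$ be a maximal laminar family of tight sets. It contains $V$ and all singletons. The *children* of a non-singleton $S\in\mathcal S$ are its maximal proper subsets in $\mathcal S$, and they partition $S$.

Steps 1 and 2 adapt standard facts about the matching polytope; compare Pulleyblank and Edmonds (1974) and Svensson and Tarnawski (2017).

**Step 1: equations for $L$.** We claim that

$$
L=\{u:\ \operatorname{supp}u\subseteq E_F,\quad u(\partial v)=0\ \ (v\in V),\quad u(E(S))=0\ \ (S\in\mathcal S)\}.\tag{4}
$$

A direction of $F$ has the form $u=\sum_M\lambda_MM$ with $\sum_M\lambda_M=0$. Here $-u(\partial v)$ is the sum of $\lambda_M$ over the matchings with hole $v$. Hence $L$ consists of the directions of $F$ with all degrees zero. No degree inequality is an equality throughout $F$. The directions of $F$ are therefore the vectors supported on $E_F$ that satisfy $u(E(S))=0$ for every tight $S$.

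It remains to show that the equations for $\mathcal S$ imply the others. Let tight sets $S,S'$ share a vertex $v$. A matching of $F$ with hole $v$ matches each of $S-v$ and $S'-v$ within itself. It therefore matches $(S\cap S')-v$ within itself, so $S\cap S'$ and $S\cup S'$ are odd. We have

$$
x(E(S\cap S'))+x(E(S\cup S'))=x(E(S))+x(E(S'))+x(E(S\setminus S',S'\setminus S)),
$$

where the last term counts the pairs between the two differences. By (2), both $S\cap S'$ and $S\cup S'$ are tight, and the last term vanishes on $F$. Thus, on $E_F$, the equations for $S$ and $S'$ have the same sum as those for $S\cap S'$ and $S\cup S'$.

Say that two sets *cross* if they meet and neither contains the other. Suppose that some tight equation is not implied, and choose such an $S$ crossing as few members of $\mathcal S$ as possible. By maximality it crosses some $S'\in\mathcal S$. The equation for $S\cap S'$ or the one for $S\cup S'$ is then also not implied. By laminarity, any member of $\mathcal S$ that crosses either of these sets also crosses $S$, whereas $S'$ crosses neither. This contradicts the choice of $S$ and proves (4).

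**Step 2: the pieces.** For a non-singleton $S\in\mathcal S$, let $E_S$ be the set of edges of $E_F$ that join different children of $S$. The sets $E_S$ partition $E_F$. Let $Q_S$ be the multigraph with the children as vertices and $E_S$ as edges.

Let $C$ be a child of $S$. A matching of $F$ with its hole in $C$ has no edge leaving $S$ or $C$, and has exactly one edge leaving each other child. It gives a perfect matching of $Q_S-C$. Thus $Q_S$ is factor-critical, and in particular it is connected and not bipartite.

Moreover, $Q_S-C$ is connected. Otherwise, let $U$ be the union of the children in one of its components. This component has a perfect matching, so $|U|$ is even. The odd sets $C\cup U$ and $S\setminus U$ satisfy

$$
x(E(C\cup U))+x(E(S\setminus U))=x(E(S))+x(E(C))\qquad(x\in F).
$$

By (2), both are tight. Then $C\cup U$ could be added to $\mathcal S$, a contradiction.

**Step 3: matchings with few restrictions.** For each $v\in V$ we construct a matching $M(v)\subseteq E_F$ with hole $v$ such that:

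- **(a)** $M(v)$ has $(|S|-1)/2$ edges inside every $S\in\mathcal S$;
- **(b)** for all $T\subseteq E$ and $S\in\mathcal S$, the restriction $M(v)|_T$ takes at most $1+6|T\cap E(S)|$ values as $v$ ranges over $S$.

A graph is factor-critical if and only if it can be built from one vertex by adding ears of odd length (Lovász, 1972). In particular, a factor-critical graph with more than one vertex has an odd cycle whose contraction leaves it factor-critical. Contract such cycles repeatedly in each $Q_S$. This extends $\mathcal S$ to a laminar family $\mathcal B$ in which the children of each non-singleton member are joined in an odd cycle by designated edges of $E_F$.

For $v\in B\in\mathcal B$, define a perfect matching $M_B(v)$ of $B-v$ recursively. It is empty when $B$ is a singleton. Otherwise, let $C$ be the child containing $v$, and take the union of the following:

- the matching $M_C(v)$;
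- the cycle edges that perfectly match the other children;
- for each other child $C'$, the matching $M_{C'}(a)$, where $a$ is the end in $C'$ of its chosen cycle edge.

Put $M(v)=M_V(v)$. Property (a) follows by induction. The construction also shows that $M(v)-M_B(v)$ is the same for all $v\in B$.

Fix $T$. Let $t(B)=|T\cap E(B)|$, and let $N(B)$ be the number of distinct restrictions $M_B(v)|_T$. If $t(B)=0$, then $N(B)=1$. For (b) it suffices to prove, by induction, that $N(B)\le6t(B)-4$ whenever $t(B)\ge1$.

Call a child $C$ of $B$ *marked* if $t(C)\ge1$. Let $h$ be the number of marked children, and let $k$ be the number of edges of $T$ that join different children of $B$. If $(h,k)=(1,0)$, then $N(B)\le N(C)$ for the marked child $C$, and the claim follows.

Otherwise $h\ge2$ or $k\ge1$. Holes in a marked child $C$ give at most $N(C)$ restrictions. To count the rest, delete the marked children and the edges of $T$ from the cycle. At most $h+k$ components remain. Moving the hole within an unmarked child does not change the restriction. Moving it two steps along a component changes the matching only inside the three children involved and on the two cycle edges between them, so this does not change the restriction either. Each component therefore gives at most two restrictions, and

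$$
N(B)\le6(t(B)-k)-4h+2(h+k)=6t(B)-2h-4k\le6t(B)-4.
$$

**Step 4: a basis.** From now on, children refer to $\mathcal S$. Fix a non-singleton $S\in\mathcal S$. Let $Y_S\subseteq\mathbb R^{E_S}$ be the space of vectors with degree zero at every vertex of $Q_S$. The entries of such a vector sum to zero. For any $y\in\mathbb R^{E_S}$, define

$$
\phi(y)=\sum_{f=aa'\in E_S}y_f\,\bigl(\mathbf 1_f+M(a)+M(a')\bigr).
$$

Each bracket has degree two at every vertex of $V$. By (a), its sum over $E(S')$, for $S'\in\mathcal S$, does not depend on $f\in E_S$. Hence (4) gives $\phi(Y_S)\subseteq L$.

We will also use the following cancellation. Suppose that $y\in Y_S$ and that $T\cap E(C)=\emptyset$ for a child $C$. By (b), $M(a)|_T$ is constant for $a\in C$, so the terms $y_fM(a)$ with $a\in C$ sum to zero on $T$. Taking $T$ to be a single edge shows that $\phi(y)-y$ is supported on edges inside the children of $S$.

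It follows that $\phi$ is injective on each $Y_S$ and that the spaces $\phi(Y_S)$ are independent. They also span $L$. Indeed, given a nonzero $u\in L$, choose a maximal $S$ with $u|_{E_S}\ne0$. Then $u$ vanishes on the edges leaving $S$. By (4), it sums to zero over the edges leaving each child. Thus $u|_{E_S}\in Y_S$. Subtract $\phi(u|_{E_S})$ and continue down the laminar family.

We now choose a basis of $Y_S$. Let $H=H(S)$ be a largest child of $S$, as in the heavy-path decomposition of Sleator and Tarjan (1983). Using Step 2, choose a spanning tree $\Gamma$ of $Q_S-H$, an edge $e_0$ at $H$, and an edge $e_1$ that closes an odd cycle with $\Gamma+e_0$. If $Q_S-H$ is not bipartite, choose $e_1$ inside it. If it is bipartite, then $e_0$ and $e_1$ join $H$ to its two different sides.

Put $\Gamma^+=\Gamma+e_0+e_1$. This spanning subgraph is connected and has exactly one cycle, which is odd, so its incidence matrix is nonsingular. For each child $C$, let $z_C$ be the vector supported on $\Gamma^+$ with degree one at $C$ and zero at the other children. Write $C(a)$ for the child containing $a$, and define

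$$
y^f=\mathbf 1_f-z_{C(a)}-z_{C(a')}\qquad(f=aa'\in E_S).
$$

Then $y^f=0$ for $f\in\Gamma^+$, and the remaining $y^f$ form a basis of $Y_S$. Their images under $\phi$, over all $S$, form our basis of $L$.

Each $y^f$ is nonzero on at most two edges at $H$. If $Q_S-H$ is not bipartite, only $e_0$ and $f$ can be such edges. If it is bipartite and $f\notin\Gamma^+$, then $f$ closes an even cycle with $\Gamma$, with $\Gamma+e_0$, or with $\Gamma+e_1$, and $y^f$ is the alternating vector of that cycle.

**Step 5: the list.** Fix a nonempty $T\subseteq E$ and put $t=|T|$. Begin the list with the vectors $M(v)|_T$ for $v\in V$. By (b), there are at most $7t$ of them. For each non-singleton $S$, let

$$
t_S=|T\cap(E(S)\setminus E(H(S)))|.
$$

Suppose first that $t_S=0$. Then $y^f$ vanishes on $T$, and the terms of $\phi(y^f)$ from children other than $H$ cancel on $T$. At most two terms $y^f_eM(a)$ remain, both with $a\in H$. So $\phi(y^f)|_T$ is a combination of at most two listed vectors.

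Suppose next that $t_S\ge1$. Define $\psi(a)=M(a)-\phi(z_{C(a)})$ for $a\in S$. Then

$$
\phi(y^f)=\mathbf 1_f+\psi(a)+\psi(a')\qquad(f=aa'\in E_S).\tag{5}
$$

On a child $C$, the restriction $\psi|_T$ takes at most $1+6|T\cap E(C)|$ values. If $aa'\in\Gamma\setminus T$, then (5) gives $\psi(a)|_T=-\psi(a')|_T$, so the two children share a value up to sign. Add the children one at a time along $\Gamma$. The number of values of $\psi|_T$ on $S\setminus H$, up to sign, is then at most

$$
1+|T\cap\Gamma|+6\sum_{C\ne H}|T\cap E(C)|\le7t_S.
$$

Put $\kappa=\phi(z_H)|_T$. For a representative $\omega$ of each of these values, add $\omega$, $\omega-\kappa$ and $-\omega-\kappa$ to the list. This adds at most $21t_S$ vectors.

Let $f=aa'\in E_S\setminus T$. If neither end is in $H$, then (5) expresses $\phi(y^f)|_T$ through two listed vectors. If $a\in H$, it gives $\phi(y^f)|_T=M(a)|_T+(\psi(a')|_T-\kappa)$, which is again a sum of two listed vectors. The only exceptions are the basis vectors with $f\in T$, and there are at most $t$ of these over all $S$.

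Finally, an edge of $T$ is counted in $t_S$ when $S$ is the smallest member of $\mathcal S$ containing it, or when it lies inside a child $C\ne H(S)$. In the second case $|S|\ge2|C|$, so that case occurs at most $\log|V|$ times. Hence $\sum_St_S\le\ell t$, and the list has at most $7t+21\ell t\le28\ell t$ members. ∎

### A.2 Proof of Proposition 2

Put $d=\dim L$. If $|A|\le g$, then restriction to $T$ is injective on $L$, so $d\le|T|$. Assume from now on that $|A|>g$.

Fix a basis as in the definition of graph-like. Call a vector *short* if it is a nonzero combination of at most $4\ell$ basis vectors. There are at most $(m+1)^{4\ell}$ choices for these basis vectors. Within their span, the zero set of a vector is determined by a maximal independent subset of the coordinate functionals that vanish on it, and such a subset has at most $4\ell$ members. Short vectors therefore have at most $(m+1)^{8\ell}\le2^{8\ell^2}$ distinct supports.

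Draw $s=\lceil8\ell^2|A|/g\rceil\le9\ell^2|A|/g$ independent uniform elements of $A$. A support with more than $g$ elements in $A$ is missed with probability at most $\exp(-8\ell^2)$. By the union bound, some draw meets all such supports of short vectors. Add it to $T$ to obtain a nonempty set $T'$ of size $t\le|T|+s$. By the hypothesis, no short vector vanishes on $T'$. It now suffices to show that $d\le200\ell t$.

Suppose that $d>200\ell t$, and take the list for $T'$. Form a bipartite multigraph on two copies of the list. Each non-exceptional basis vector gives one edge, joining two listed vectors that span its restriction to $T'$. The number of vertices is at most $56\ell t<d<2^\ell$. The number of edges is at least $d-t>3\cdot56\ell t$. Repeatedly deleting vertices of degree at most three therefore leaves a nonempty subgraph of minimum degree at least four.

Grow a breadth-first tree in this subgraph. If at most one non-tree edge had an end at depth less than $\ell$, then every vertex at such a depth would have at least two children. There would then be at least $2^\ell$ vertices, which is impossible. So there are two such edges. Together with the tree paths from their ends to the root, they form a subgraph with at most $4\ell$ edges and more edges than vertices.

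The restrictions to $T'$ of the corresponding basis vectors lie in the span of the vertices of this subgraph. They are therefore linearly dependent. This gives a short vector that vanishes on $T'$, a contradiction. ∎

### A.3 Proof of Proposition 3

We first treat one tier.

**Lemma 1.** *Let $A\subseteq E$, let $U\subseteq\mathbb R^A$ be a subspace of dimension $d$, and let $\xi$ satisfy (1). There are a fixed set $D\subseteq A$ with $|D|\le d/(p\varepsilon)$ and a set $T(\xi)\subseteq A$ with $\mathbb E|T(\xi)|\le8\varepsilon d$ such that every $u\in U$ vanishing on $T(\xi)$ and on $\{e\in A:\xi_e=1\}$ is supported on $D$.*

*Proof.* We may assume that $d\ge1$. For $I\subseteq A$, let $U(I)$ be the space of vectors in $U$ that vanish on $I$. Choose $\eta>0$ such that

$$
\sum_{e\in I'}u_e^2\ge\eta\|u\|^2\quad\text{whenever } I,I'\subseteq A,\ \ u\in U(I),\ \ u\perp U(I\cup I').\tag{6}
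$$

This is possible because there are finitely many pairs $(I,I')$, and each quadratic form is positive definite on the indicated space.

Let $a_e\in U$ be the vector with $\langle a_e,u\rangle=u_e$ for all $u\in U$, and put $\tau=p\varepsilon$. For $\theta\in[0,\infty)^A$, define an operator on $U$ by

$$
N_\theta=\eta\,\mathrm{Id}+\sum_{e\in A}\exp(-\theta_e)\,a_ea_e^{\mathsf T}.
$$

The function $\ln\det N_\theta+\tau\sum_e\theta_e$ is continuous and tends to infinity with $\|\theta\|$. Fix a minimizer $\theta$, and put $\bar a_e=\exp(-\theta_e/2)N_\theta^{-1/2}a_e$.

The partial derivative with respect to $\theta_e$ is $\tau-\|\bar a_e\|^2$. Hence $\|\bar a_e\|^2\le\tau$, with equality when $\theta_e>0$. Also $\sum_e\bar a_e\bar a_e^{\mathsf T}\preceq\mathrm{Id}$, which implies

$$
\sum_e\|\bar a_e\|^2\le d,\qquad\sum_{e,f}\langle\bar a_e,\bar a_f\rangle^2\le d.
$$

In particular, $D=\{e:\theta_e>0\}$ has at most $d/\tau$ elements.

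Let $Z=\sum_e(1-\xi_e/p)\,\bar a_e\bar a_e^{\mathsf T}$. By (1), the expectation of $(1-\xi_e/p)(1-\xi_f/p)$ is at most $1/p$ when $e=f$, and at most $\varepsilon$ otherwise. Therefore

$$
\mathbb E\|Z\|_F^2\le\frac1p\sum_e\|\bar a_e\|^4+\varepsilon\sum_{e\ne f}\langle\bar a_e,\bar a_f\rangle^2\le\frac{\tau d}{p}+\varepsilon d=2\varepsilon d.
$$

Put $I=\{e\in A:\xi_e=1\}$ and $I'=A\setminus D$. Let $U'$ be the orthogonal complement of $U(I\cup I')$ in $U(I)$. Choose $T(\xi)\subseteq I'$ of size $\dim U'$ such that $U(I\cup T(\xi))=U(I\cup I')$. This gives the required statement about supports.

It remains to bound $\dim U'$. For $u\in U'$, put $z=N_\theta^{1/2}u$. Since $u$ vanishes on $I$,

$$
\langle z,Zz\rangle=\sum_e\exp(-\theta_e)u_e^2=\|z\|^2-\eta\|u\|^2.
$$

As $\theta$ vanishes on $I'$, the middle expression is at least $\eta\|u\|^2$ by (6). Hence $\langle z,Zz\rangle\ge\|z\|^2/2$. By the min–max principle, $Z$ has at least $\dim U'$ eigenvalues that are at least $1/2$. Thus $|T(\xi)|\le4\|Z\|_F^2$, and taking expectations completes the proof. ∎

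We return to Proposition 3. For each tier $A$ of $r$, take the vectors of $L$ that vanish on $T$ and on all higher tiers, and let $U_A$ be the space of their restrictions to $A$. Applying rank–nullity from the highest tier downward gives $\sum_A\dim U_A\le d$. Apply Lemma 1 to each $U_A$ to obtain $D_A$ and $T_A(\xi)$, and put $T'=T\cup\bigcup_AT_A(\xi)$. The first inequality follows.

Now let $e\in X(L,(r,\xi),T')$ lie in tier $A$ of $r$. Then $e\in X(L,r,T)$. If $\xi_e=0$, a vector that exposes $e$ restricts to a member of $U_A$ vanishing on $T_A(\xi)$ and on the sampled edges of $A$. So $e\in D_A$. Consequently

$$
X(L,(r,\xi),T')\subseteq\{e\in X(L,r,T):\xi_e=1\}\cup\bigcup_AD_A,
$$

which gives the second inequality. ∎

### A.4 Proof of Theorem 1

The lengths of the seed and the weights were computed in Section 2. We prove by induction that

$$
\mathbb E\dim L_i\le m\Lambda^{-i}\qquad(i\le R).\tag{7}
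$$

This is trivial for $i\le0$. Fix $i\ge1$ and put $\Delta=m\Lambda^{-i}$. For $0\le j\le K$, let

$$
L^{(j)}=L_{\,i-2^{j+1}+1}.
$$

This space is determined by the blocks that precede the window $I_{ij}$. The spaces are nested, with $L^{(K)}\supseteq\dots\supseteq L^{(0)}\supseteq L_i$. The induction hypothesis gives $\mathbb E\dim L^{(j)}\le\Delta\Lambda_j^2$.

Start with the ranking that has a single tier, and with $T=\emptyset$. Process the samples of round $i$ in order. For a sample from $I_{ij}$, condition on all seed bits that precede its half-window. This fixes $L^{(j)}$, the current ranking and the current set $T$, while the sample still satisfies (1). Apply Proposition 3 to $L^{(j)}$ with $p=\Lambda_j^{-7}$ and $\varepsilon=\Lambda_j^{-3}$. Then refine the ranking by the sample and replace $T$ by $T'$. After the last sample, the ranking is $r_i$.

Let $x_j$ be the expected number of exposed edges for $L^{(j)}$ after both samples of $I_{ij}$. We show by downward induction on $j$ that $x_j\le\Delta\Lambda_j^{13}$.

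Before these two samples, the expected number is at most $\Delta\Lambda_j^{26}$. For $j=K$, this holds because $m=\Delta\Lambda^i\le\Delta\Lambda_K$. For $j<K$, it follows from (3) and the bound $x_{j+1}\le\Delta\Lambda_{j+1}^{13}=\Delta\Lambda_j^{26}$. The two applications of Proposition 3 then give

$$
x_j\le\Lambda_j^{-14}\cdot\Delta\Lambda_j^{26}+2\Lambda_j^{10}\cdot\Delta\Lambda_j^2=3\Delta\Lambda_j^{12}\le\Delta\Lambda_j^{13}.
$$

Let $T$ now denote the final set, and put $A=X(L_i,r_i,T)$. By (3) and Proposition 3,

$$
\mathbb E|A|\le x_0\le\Delta\Lambda^{13},\qquad
\mathbb E|T|\le\sum_{j=0}^K16\Lambda_j^{-3}\cdot\Delta\Lambda_j^2\le\frac{32\Delta}{\Lambda}.
$$

Take any nonzero $u\in L_i$ that vanishes on $T$, and consider the highest tier of $r_i$ on which it is nonzero. Its support in that tier is contained in $A$, and by (V) it has more than $g$ elements. The space $L_i$ is graph-like by Proposition 1. Proposition 2 therefore applies for every value of the seed. Since $\Lambda\ge2^{13}\ell$ and $g=\Lambda^{16}$, it gives

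$$
\mathbb E\dim L_i\le200\ell\left(\frac{32\Delta}{\Lambda}+\frac{9\ell^2\Delta}{\Lambda^3}\right)\le\Delta\left(\frac{6400}{2^{13}}+\frac{1800}{2^{39}}\right)<\Delta .
$$

This proves (7). By Markov's inequality, $\Pr(L_R\ne\{0\})\le m\Lambda^{-R}\le\delta$. The theorem now follows from the last observation of Section 3.1. ∎

### A.5 Proof of Proposition 4

Let $L_i$ be the span of the differences between the common bases that survive round $i$. For $i\le0$, use all common bases. These spaces have the three properties listed in Section 3.1. The proof of Theorem 1 applies once we show that they are graph-like.

The convex hull of the common bases is the intersection of the two base polytopes (Edmonds, 1970). On any face, the sets whose rank inequalities are equalities for one matroid are closed under union and intersection. Their indicator vectors are therefore spanned by those of a maximal chain. As in Gurjar and Thierauf (2017), the directions of the face are then the vectors that are supported on a fixed set and sum to zero on each part of two partitions. These are the circulations of a bipartite multigraph with the parts as vertices and all edges oriented from the first partition to the second.

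Choose a rooted spanning forest, and let $\psi(a)$ be the signed path to $a$ from its root. The fundamental cycles form a basis, and the one for $f=(a,a')$ is $\mathbf 1_f+\psi(a)-\psi(a')$. The restriction $\psi(a)|_T$ is either zero or determined by the last edge of $T$ on the path. It thus takes at most $|T|+1$ values. These values form the required list, and the exceptions are the basis vectors with $f\in T$. ∎

### A.6 Proof of Proposition 5

Kane et al. (2017) proved the following. If the edges of $K_{k,k}$ are labelled by elements of an abelian group so that every simple cycle has nonzero alternating sum, then the group has at least $2^{k/2-2}$ elements.

Choose $h'=\min(h,2^s)$ distinct seeds. Label each edge of $K_{n/2,n/2}$ by its $h'$ weights, viewed as an element of $(\mathbb Z/nW\mathbb Z)^{h'}$. This group has fewer than $2^{n/4-2}$ elements, so some simple cycle has alternating sum zero. The corresponding integer sums have absolute value at most $nW/2$, so they are zero as well.

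Let $G$ consist of this cycle and a perfect matching of the remaining vertices. Then $G$ has exactly two perfect matchings, and they tie under all $h'$ seeds. Hence $h'/2^s\le\delta<1$. This forces $h'=h$, and so $2^s\ge h/\delta$. ∎

## References

Anari, N. and Vazirani, V. V. (2020). Matching is as easy as the decision problem, in the NC model. *ITCS*.

Chari, S., Rohatgi, P., and Srinivasan, A. (1995). Randomness-optimal unique element isolation with applications to perfect matching and related problems. *SIAM Journal on Computing*, 24:1036–1050.

Chatterjee, A., Ghosh, S., Gurjar, R., Raj, R., and Thierauf, T. (2026). Bipartite matching is in NC. ECCC TR26-100.

Cohen, M. B., Lee, Y. T., Musco, C., Musco, C., Peng, R., and Sidford, A. (2015). Uniform sampling for matrix approximation. *ITCS*.

Drineas, P., Kannan, R., and Mahoney, M. W. (2006). Fast Monte Carlo algorithms for matrices I: Approximating matrix multiplication. *SIAM Journal on Computing*, 36:132–157.

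Edmonds, J. (1965). Maximum matching and a polyhedron with 0,1-vertices. *Journal of Research of the National Bureau of Standards B*, 69:125–130.

Edmonds, J. (1970). Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 69–87.

Fenner, S., Gurjar, R., and Thierauf, T. (2016). Bipartite perfect matching is in quasi-NC. *STOC*. arXiv:1601.06319.

Gurjar, R. and Thierauf, T. (2017). Linear matroid intersection is in quasi-NC. *STOC*.

Gurjar, R., Thierauf, T., and Vishnoi, N. K. (2021). Isolating a vertex via lattices: Polytopes with totally unimodular faces. *SIAM Journal on Computing*, 50. arXiv:1708.02222.

Kane, D., Lovett, S., and Rao, S. (2017). The independence number of the Birkhoff polytope graph, and applications to maximally recoverable codes. *FOCS*. arXiv:1702.05773.

Karger, D. R., Klein, P. N., and Tarjan, R. E. (1995). A randomized linear-time algorithm to find minimum spanning trees. *Journal of the ACM*, 42:321–328.

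Lovász, L. (1972). A note on factor-critical graphs. *Studia Scientiarum Mathematicarum Hungarica*, 7:279–280.

Lubotzky, A. and Zelmanov, E. (2008). Dimension expanders. *Journal of Algebra*, 319:730–738.

Mulmuley, K., Vazirani, U. V., and Vazirani, V. V. (1987). Matching is as easy as matrix inversion. *Combinatorica*, 7:105–113.

Nederlof, J., Pilipczuk, M., Swennenhuis, C. M. F., and Węgrzycki, K. (2022). Isolation schemes for problems on decomposable graphs. *STACS*. arXiv:2105.01465.

Pulleyblank, W. and Edmonds, J. (1974). Facets of 1-matching polyhedra. In *Hypergraph Seminar*, Lecture Notes in Mathematics 411.

Shoup, V. (1990). New algorithms for finding irreducible polynomials over finite fields. *Mathematics of Computation*, 54:435–447.

Sleator, D. D. and Tarjan, R. E. (1983). A data structure for dynamic trees. *Journal of Computer and System Sciences*, 26:362–391.

Svensson, O. and Tarnawski, J. (2017). The matching problem in general graphs is in quasi-NC. *FOCS*. arXiv:1704.01929.

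van Melkebeek, D. and Prakriya, G. (2019). Derandomizing isolation in space-bounded settings. *SIAM Journal on Computing*, 48:979–1021.

Wegman, M. N. and Carter, J. L. (1981). New hash functions and their use in authentication and set equality. *Journal of Computer and System Sciences*, 22:265–279.
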